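\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\K}{\mathcal K}
\newcommand{\M}{\mathcal M}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\N}{\mathcal N}
\newcommand{\E}{\mathcal E}
\newcommand{\sH}{\mathsf H}
\newcommand{\sP}{\mathsf P}
\newcommand{\sT}{\mathsf T}
\newcommand{\sE}{\mathsf E}
\newcommand{\sL}{\mathsf L}
\newcommand{\one}{\mathbf 1}
\newcommand{\m}{\mathfrak m}
\newcommand{\perf}{\mathrm{perf}}
\newcommand{\cris}{\mathrm{cris}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\NS}{NS}

\begin{document}
\begin{center}
\textbf{\Large Purity and the Tate Conjecture\\[2mm] for Surfaces of Geometric Genus Two}
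\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vskip 0.5cm

Let $p$ be an odd prime, let $k=\overline{\F}_p$, and let $W=W(k)$. A variety is a reduced separated $k$-scheme of finite type. Points are closed unless we say otherwise. The letter $\ell$ denotes a prime different from $p$.

Let $Y$ be a smooth projective surface over $k$, with a model over $\F_q$. A \textbf{Tate class} is an element of $H^2(Y,\Q_\ell(1))$ fixed by an open subgroup of $\mathrm{Gal}(k/\F_q)$. The \textbf{Tate conjecture} for $Y$ says that the Tate classes are spanned by classes of divisors. It implies the usual form of the conjecture for every model of $Y$ over a finite field.

The Newton slopes of the $F$-crystal $H^2_{\cris}(Y/W)/\text{torsion}$ lie in $[0,2]$ and are symmetric about $1$. We call $Y$ \textbf{narrow} if they all lie in $[\frac12,\frac32]$. Equivalently, $\alpha/\sqrt q$ is an algebraic integer for every eigenvalue $\alpha$ of Frobenius on $H^2(Y,\Q_\ell)$.

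Example: A K3 surface is narrow if and only if it is not ordinary. If $h^1(\OO_Y)=0$ and $p_g(Y)=2$, then $Y$ is narrow if and only if none of $(2,0)$, $(1,0)$, $(3,1)$ is a break point of its Newton polygon (see Step 4 below).

Let $(m,e)$ be $(3,6)$ or $(5,2)$, and let
$$f(t,y)=y^m+a_1(t)y^{m-1}+\cdots+a_m(t),\qquad a_i\in k[t],\quad \deg a_i\le ei.$$
The equation $z^2=f(t,y)$ defines a double cover $X_f$ of the $e$-th Hirzebruch surface, branched along the curve $f=0$ and the negative section. We call $f$ \textbf{admissible} if $X_f$ has only rational double points. In that case $Y_f$ denotes the minimal resolution; it has $h^1(\OO)=0$ and $p_g=2$.

For $(m,e)=(3,6)$, the $Y_f$ are exactly the relatively minimal elliptic surfaces over $\PP^1$ with a section and of height $\chi(\OO)=3$. They have Kodaira dimension one. For $(m,e)=(5,2)$, they are the Horikawa surfaces with $K^2=1$ and $p_g=2$, blown up at the base point of the canonical pencil. They are of general type. Each family has $28$ moduli.

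\noindent\textbf{Earlier results:}

\textbf{Theorem 0 (J. Tate, [Ta66a])} {\it For abelian varieties $A,A'$ over $\F_q$, the space $\Hom(A',A)\otimes\Q_\ell$ is the space of Galois equivariant maps $H^1(A_k,\Q_\ell)\to H^1(A'_k,\Q_\ell)$.}

\textbf{Theorem 1 ([ASD73], [NO85], [Ma14], [Ch13], [MP15])} {\it The Tate conjecture holds for K3 surfaces over $k$.}

In particular it holds for elliptic surfaces over $\PP^1$ of height at most two. Hamacher, Yang and Zhao [HYZ22] and Guo and Yang [GY25] treat further families with $p_g=1$. Like [MP15], they reduce the Kuga--Satake construction modulo $p$. That construction has no counterpart in characteristic zero for a family with $p_g\ge2$ and large monodromy, cf.\ [De72].

\textbf{Theorem 2 (Y. Yang, [Ya10]; J. Li, [Li14, Theorem 5 and Lemma 1])} {\it Let $\mathfrak C$ be an $F$-crystal over a reduced locally Noetherian $\F_p$-scheme $S$, and let $P_0$ be a point of the plane. The locus $S_{P_0}$ where $P_0$ is a break point of the Newton polygon is affine over $S$. Its complement in its closure is empty or of pure codimension one.}

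This refines the purity theorems of de Jong and Oort [JO00] and of Vasiu [Va06]. We will also use the next two results.

\textbf{Theorem 3 (M. Morrow, [Mo19]; see also [LP17, \S3])} {\it Let $\Y$ be smooth and proper over $k[[\tau]]$, and let $\mathcal L$ be a line bundle on the closed fibre. If the crystalline class of $\mathcal L$ extends to a horizontal element of $H^2_{\cris}(\Y/W[[\tau]])[1/p]$, then a positive power of $\mathcal L$ extends to $\Y$.}

The proof in [LP17] works with \'etale sheaves and ends with Grothendieck's existence theorem, so $\Y$ may be an algebraic space.

\textbf{Theorem 4 (H. Hironaka and H. Matsumura, [HM68, Theorems 2.7 and 3.3])} {\it Let $V\to\PP^n$, $n\ge 2$, be a surjective morphism from an irreducible projective variety. Every rational function on the formal completion of $V$ along the preimage of a hyperplane is a rational function on $V$.}

\noindent The purpose of this paper is to prove the following theorem.

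\textbf{Theorem 5} {\it Let $(m,e)$ be $(3,6)$ or $(5,2)$, and let $f$ be admissible. If $Y_f$ is narrow, then the Tate conjecture holds for $Y_f$.}

In every odd characteristic, the narrow surfaces in either family depend on at least $25$ moduli (Proposition 1). For the corresponding elliptic curves over $\F_q(t)$ we obtain the Birch and Swinnerton-Dyer conjecture in every analytic rank (Corollary 1).

Here is the idea. Let $E$ be a supersingular elliptic curve. If $Y$ is narrow, then $H^2(Y)(1)\otimes H^1(E)$ has slopes in $[0,1]$, as the $H^1$ of an abelian variety does. By purity, $Y_f$ moves in a complete three-dimensional family of narrow surfaces. We arrange that over an ample divisor the transcendental cohomology comes from two K3 surfaces. Starting from this divisor, we construct an abelian scheme whose $H^1$ is the tensor product above. It gives a $\Q$-structure on the Tate classes and shows that their deformation loci are algebraic. These loci have codimension at most $p_g=2$, so they meet the divisor, where Theorem 1 applies.

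Extending an abelian scheme from an ample subvariety by Serre--Tate theory and formal algebraization is the method of Krishnamoorthy and P\'al [KP21]. Lemma 4 is a version of it for singular and reducible divisors. Moving a surface inside a Newton stratum to a locus where the conjecture is known is the strategy of [Ma14]. Simultaneous resolutions are used for the Tate conjecture in [GY25]. The Horikawa surfaces attached to two K3 surfaces are studied over $\mathbb C$ in [PZ19].

\textbf{Proof of Theorem 5:} The proof has six steps.

\noindent\textbf{Step 1. Systems of realizations.}

A \textbf{system} on a variety $S$ is a pair $\sH=(H_p,H^p)$ given on a model of $S$ over a finite field. Here $H_p$ is a convergent $F$-isocrystal, and $H^p=(H_\ell)_\ell$ is a free lisse $\widehat\Z^p$-sheaf tensored with $\Q$. A morphism is a pair of morphisms defined over some finite field. We enlarge finite fields of definition without comment, and we write $\one$ for the unit object.

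Suppose that $S$ is smooth and connected. A morphism of systems is then determined by one fibre, and a morphism given on a dense open subset extends to $S$, cf.\ [Ke22, \S5]. Over $S$, and also over $k[[\tau]]$, $p$-divisible groups are anti-equivalent to Dieudonn\'e crystals [Jo95]. We use smooth alterations [Jo96] freely.

An abelian scheme $A$ has a system $\sH^1(A)$. A morphism $\sH^1(A)\to\sH^1(A')$ is \textbf{algebraic} if it comes from $\Hom(A',A)\otimes\Q$.

\textbf{Lemma 1} {\it Let $S$ be connected, and let $u:\sH^1(A)\to\sH^1(A')$ be algebraic at one point. Then $u$ is algebraic at every point. If $S$ is smooth, then $u$ is algebraic.}

\textbf{Proof of Lemma 1:} Joining points by chains of curves and normalizing, we may assume that $S$ is smooth. After scaling, $u$ comes from a homomorphism $\theta$ at a point $s$, and $u_p$ comes from a homomorphism of $p$-divisible groups over $S$. By the Serre--Tate theorem, $\theta$ extends over $\widehat\OO_{S,s}$. So the unramified $S$-scheme $\underline{\Hom}(A',A)$ is \'etale at $\theta$, and $\theta$ extends to a connected \'etale neighbourhood of $s$. Its realization there is $u$, so it descends to an open subset of $S$. Since $S$ is normal, it extends to $S$. $\blacksquare$

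\textbf{Lemma 2} {\it Let $S$ be a dense open subset of an irreducible projective variety $\overline S$. Let $\sH$ be a system on $S$ with slopes in $[0,1]$. After a smooth projective alteration of $\overline S$, the $F$-isocrystal $H_p$ comes from a $p$-divisible group on $S$.}

\textbf{Proof of Lemma 2:} We work over a finite field of definition and may assume that $S$ is smooth. Let $\kappa$ be its function field. For an affine open $\Spec R$, choose a smooth $p$-adically complete lift $\tilde R$ with a Frobenius lift $\phi$. Then $H_p$ gives a finite projective $\tilde R[1/p]$-module $M$, with a connection and an isomorphism $F:\phi^*M\to M$.

Let $C$ be the completion of $\tilde R_{(p)}$. The space $M_C=M\otimes_{\tilde R}C$ has a lattice $N_0$ which is a crystal over $\kappa$. Put
$$N_1=\sum_{i\ge0}F^i(\phi^{i*}N_0),\qquad N_C=\bigcap_{i\ge0}p^{-i}F^i(\phi^{i*}N_1).$$
The first is a lattice because the slopes are $\ge0$, and the second because they are $\le1$. Both are stable under the connection, and $pN_C\subset F(\phi^*N_C)\subset N_C$. So $N_C$ is a Dieudonn\'e crystal over $\kappa$.

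Put $\tilde R_\infty=W(R^{\perf})$ and $C_\infty=W(\kappa^{\perf})$. Write $M\otimes\tilde R_\infty$ as the image of an idempotent $\epsilon$ of $\tilde R_\infty[1/p]^n$. Adding a lattice in the kernel of $\epsilon$ to $N_C\otimes C_\infty$ gives a $\kappa^{\perf}$-point of the Witt vector affine Grassmannian. This Grassmannian is a union of perfections of projective varieties [BS17]. After an alteration, the point therefore extends over the perfection of the whole base. The extended lattice is stable under $\epsilon$, since it is so generically. One alteration serves for a finite affine cover of $S$.

We may thus assume that, for each $R$ in a cover, $N_C\otimes C_\infty$ extends to a finite projective lattice $N_\infty\subset M\otimes\tilde R_\infty$. Let $N$ be the kernel of $M\to M_C/N_C$. The map $\tilde R\to\tilde R_\infty$ is faithfully flat, and $(C/p^j)\otimes\tilde R_\infty=C_\infty/p^j$. Hence
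$$N\otimes\tilde R_\infty=(M\otimes\tilde R_\infty)\cap(N_C\otimes C_\infty)=N_\infty,$$
and $N$ is finite projective. It is stable under the connection, $F$ and $pF^{-1}$. The modules $N$ glue to a Dieudonn\'e crystal on $S$. $\blacksquare$

For a smooth projective surface $Y$, we have an orthogonal decomposition
$$\sH^2(Y)(1)=(\NS(Y)_\Q\otimes\one)\oplus\sT(Y).$$
The transcendental part $\sT(Y)$ is functorial for dominant rational maps.

\textbf{Lemma 3} {\it Let $\Y,\Y'$ be smooth proper algebraic spaces over a smooth connected variety $S$, whose fibres are surfaces. Let $g:\mathcal U\to\mathcal U'$ be a finite surjective morphism between fibrewise dense open subspaces. The graph of $g$ on the generic fibre induces a morphism $\sH^2(\Y')\to\sH^2(\Y)$. At every $s\in S$, this morphism sends $\NS(Y'_s)_\Q$ to $\NS(Y_s)_\Q$ and equals $g_s^*$ on $\sT(Y'_s)$.}

\textbf{Proof of Lemma 3:} A subspace of $\Y\times_S\Y'$ which is closed and flat over $S$ has a cycle class. It is given by the Chern character of its structure sheaf and commutes with base change. The closure of the graph is flat over a dense open subset $S^\circ$. It defines the morphism there, and the morphism extends to $S$.

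To compute the fibre at $s$, take the flat limit along a smooth curve through $s$ which meets $S^\circ$. The graph of $g$ is closed in $\mathcal U\times\Y'$ and in $\Y\times\mathcal U'$. So the limit cycle is the closure of the graph of $g_s$ plus products of curves. Such products kill $\sT(Y'_s)$, and all algebraic correspondences preserve divisor classes. $\blacksquare$

By a \textbf{family} we mean a flat projective morphism $\X\to S$ whose fibres are surfaces with rational double points, together with a line bundle $\xi$ which is nef and big on the fibres. It is \textbf{resolvable} if, Zariski locally on $S$, it has a simultaneous minimal resolution by a smooth proper algebraic space.

A family over an irreducible $S$ becomes resolvable after a finite surjective base change. Indeed, by [Ar74] a resolution exists over a finite surjective cover of each strictly henselian local scheme of $S$. These covers have sections over the local rings of the absolute integral closure of $S$, and we conclude by quasi-compactness.

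Let $\X$ be resolvable over a smooth connected $S$. The local resolutions agree over a dense open subset, so their systems $\sH^2$ glue. Let $\sP(\X)\subset\sH^2(1)$ be the orthogonal complement of $\xi$, with the negative of the cup product. Lemma 3, applied to the identity of the smooth locus, shows that the decomposition
\begin{equation}\label{dec}
\sP(\X)_s=(N_s\otimes\one)\oplus\sT(Y_s)
\end{equation}
does not depend on the local resolution. Here $N_s$ is the $\Q$-space of primitive divisor classes. It is positive definite by the Hodge index theorem. For the same reason, the formation of $\sP(\X)$ commutes with pullback to smooth connected varieties, by isomorphisms which respect \eqref{dec}.

\noindent\textbf{Step 2. Extension from an ample divisor.}

Let $\sH$ be a system on $S$ with slopes in $[0,1]$ and a perfect alternating pairing with values in $\one(-1)$. A \textbf{model} of $\sH$ is an abelian scheme $A$ with an isomorphism $\sH^1(A)\simeq\sH$, under which the pairing is a positive rational multiple of the pairing of a polarization. Two models over a point are \textbf{equivalent} if the resulting isomorphism between their systems is algebraic.

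An \textbf{abelian structure} on $\sH$ is an equivalence class of models at each point of $S$, such that all these classes are induced by one model over a smooth variety which is proper and surjective over $S$. Abelian structures can be pulled back.

Fix a supersingular elliptic curve $E$. Put $\sE=\sH^1(E)$, and let $Q$ be the quaternion algebra of algebraic endomorphisms of $\sE$. If $N$ is a positive definite quadratic space over $\Q$, an orthogonal basis makes $E^{\dim N}$ a model of $N\otimes\sE$. We call it the \textbf{standard model}.

\textbf{Lemma 4} {\it Let $\overline S$ be a normal irreducible projective variety with a surjection $\overline S\to\PP^n$, $n\ge2$. Let $D$ be the reduced preimage of a hyperplane, let $S\supset D$ be open, and let $\sH$ be as above. Every abelian structure on $\sH|_D$ extends to $S$. The extension is induced by a model over a smooth alteration of $S$.}

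\textbf{Proof of Lemma 4:} Let $\overline S{}'\to\overline S$ be an alteration as in Lemma 2. Let $S'$ and $D'$ be the reduced preimages of $S$ and $D$. The $p$-divisible group and a lattice in $H^p$ give a group $G=G_p\oplus\bigoplus_\ell G_\ell$ on $S'$ with system $\sH$. A positive multiple of the pairing defines an isogeny $\lambda:G\to G^\vee$ of finite degree. After a further alteration we trivialize $G[4]$. Let $\A$ be the quasi-projective fine moduli scheme of abelian schemes with a polarization of this degree and a level $4$ structure.

{\it An abelian scheme on $D'$.} Choose a proper surjection $\pi:T\to D'$, with $T$ smooth, and a model $A_T$ which induces the given structure. After an isogeny we have $A_T[\infty]=G_T$, where $A_T[\infty]$ is the union of the torsion subgroup schemes. Then $\lambda$ is a polarization, and we get a morphism $T\to\A$.

At two points of a fibre of $\pi$ the models are equivalent. The quasi-isogeny between them is the identity on $G$, so it is an isomorphism which respects the polarization and the level structure. Hence $T\to\A$ and all the isomorphisms $A_T[j]\simeq G_T[j]$ are constant on the fibres of $\pi$.

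Let $D^\sharp$ be the relative spectrum of the subalgebra of $\pi_*\OO_T$ formed by the functions which are constant on fibres. The map $T\to\A$ factors through $D^\sharp$. The isomorphisms descend as well, since they are sections of affine $D^\sharp$-schemes. The map $D^\sharp\to D'$ is finite and bijective, so a power of the geometric Frobenius of $D'$ factors through it. Compose our alteration with the same power of the Frobenius of $\overline S{}'$. We then have a polarized abelian scheme $A_0$ on $D'$, with $A_0[\infty]=G|_{D'}$, which induces the given structure.

{\it Algebraization.} By the Serre--Tate theorem, $(G,\lambda)$ determines a polarized deformation of $A_0$ over each infinitesimal neighbourhood of $D'$. This gives a morphism from the formal completion of $S'$ along $D'$ to $\A$. Embed $\A$ in a projective space and apply Theorem 4 to the ratios of coordinates. They are rational functions on $S'$. A rational function which lies in a completed local ring lies in the local ring. So the morphism extends to a neighbourhood of $D'$, and gives an abelian scheme $A$ there.

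Each formal isomorphism $A[j]\simeq G[j]$ is a formal section of a vector bundle. By Theorem 4 again, it is a rational section, regular along $D'$. Thus $A[\infty]\simeq G$ over the function field. By uniqueness, all these extensions are defined over the same finite field as the formal data.

Since $G_\ell$ is \'etale on $S'$, the criterion of N\'eron--Ogg--Shafarevich shows that $A$ has good reduction at every discrete valuation centred on $S'$. So the closure of the graph of $S'\dashrightarrow\A$ is proper over $S'$. Let $T'$ be a smooth alteration of this closure. The generic isomorphism $A[\infty]\simeq G$ extends over $T'$ by [Jo98]. We obtain a model over $T'$ which induces the given classes above $D$.

{\it Descent to $S$.} Let $T'\to T_1\to S$ be the Stein factorization. As $S$ is normal, $T_1\to S$ is universally open. So every irreducible component of $T_1\times_ST_1$ surjects onto $S$. The map $T'\times_ST'\to T_1\times_ST_1$ is proper and surjective with connected fibres. Hence every connected component of $T'\times_ST'$ has a point above $D$. The two pullbacks of the model are equivalent at that point, and so at every point by Lemma 1. $\blacksquare$

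\noindent\textbf{Step 3. K3 surfaces.}

\textbf{Lemma 5} {\it To each non-ordinary K3 surface $K$ over $k$ with a quasi-polarization of degree two, one can attach a class $\mathbf A(K)$ of models of $\sT(K)\otimes\sE$ with the following properties.

(a) The action of $Q$ through $\sE$ is algebraic.

(b) Let $\K\to S$ be a resolvable family of such surfaces, with $S$ smooth and connected. The products of the $\mathbf A(K_s)$ with the standard models of $N_s\otimes\sE$ form an abelian structure on $\sP(\K)\otimes\sE$.}

\textbf{Proof of Lemma 5:} The primitive K3 lattice of degree two has rank $21$ and discriminant group $\Z/2$. Let $\M$ be the special fibre of its GSpin Shimura variety, at a neat level which is hyperspecial at $p$. We use the following facts.

\begin{itemize}
\item[1.] The variety $\M$ is smooth of dimension $19$. The Kuga--Satake abelian scheme $A^{\rm KS}$ makes it finite over a Siegel moduli scheme. There is a system $\sL\subset\End\sH^1(A^{\rm KS})$ of rank $21$. The special endomorphisms at $s$, that is, those whose realizations lie in $\sL_s$, span a positive definite $\Q$-space $L_s$. They span the Tate classes of $\sL_s$, and the deformation locus of each is cut out by one equation [MP15], [MP16]. The characteristic polynomials of Frobenius on $\sL$ are rational and the same in all realizations [Ki17].

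\item[2.] There is a projective compactification $\overline\M$ whose boundary has dimension at most one. A power of the Hodge line bundle $\omega$ extends to an ample bundle on it [MP19].

\item[3.] There are closed strata $\M=\M_1\supset\cdots\supset\M_{11}$. For $h\le10$, the locus $\M_{h+1}$ is cut out in $\M_h$ by a section $\mathrm{Ha}_h$ of $\omega^{p^h-1}$. The difference $\M_h\setminus\M_{h+1}$ is smooth of dimension $20-h$, and $\sL$ has slopes $-\frac1h,0,\frac1h$ there. The locus $\M_{11}$ is supersingular, of dimension $9$. This is [Og01], applied to the versal K3 crystal on $\M$.

\item[4.] The variety $\M$ is finite \'etale over the orthogonal Shimura stack $\M'$, and $\sL$ descends to $\M'$. The orientation double cover of the stack of quasi-polarized K3 surfaces of degree two has an \'etale period map to $\M'$. This map identifies $\sL$ with the primitive cohomology, and $L_s$ with the primitive divisor classes [MP15], [IIK21].
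\end{itemize}

\textbf{Claim 1:} {\it $\M_3$ is proper.}

Take a smooth curve over $\F_q$ mapping to $\M_3$. If $A^{\rm KS}$ does not have potentially good reduction at a boundary point, we may assume that this point is rational and that the local monodromy is unipotent. Its logarithm is a nonzero map $\Q_\ell(1)\to\wedge^2L_\ell$, equivariant for the local Galois group. Indeed, $\wedge^2L_\ell$ is the Lie algebra of the spin group. So $q^{-1}$ is an eigenvalue of geometric Frobenius on the inertia invariants of $(\wedge^2L_\ell)^{\otimes3}(-2)$.

At points of the curve, the Frobenius eigenvalues of this sheaf are units away from $p$, and its slopes are $\ge0$. Thus the eigenvalues are algebraic integers. By Deligne's integrality theorem [De73], so are the eigenvalues on the inertia invariants. This is a contradiction, and Claim 1 follows from Fact 1.

Let $Z$ be normal, irreducible and finite over $\M$. Assume that $\dim Z\ge3$ and that its generic point lies over $\M_h\setminus\M_{h+1}$. Let $\overline Z$ be its normal compactification which is finite over $\overline\M$. By Fact 2:

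$(*)$ {\it A power of $\mathrm{Ha}_h$ extends to a section of an ample line bundle on $\overline Z$. Its zero locus is the closure of its zero locus on $Z$.}

In particular, the zero locus on $Z$ is a nonempty divisor. Repeating this at most ten times gives:

\textbf{Claim 2:} {\it An irreducible variety of dimension $\ge17$ which is finite over $\M$ has a point above $\M_{11}$.}

We now construct an abelian structure on $\sL\otimes\sE$ over $\M_h$, by descending induction from $h=11$ to $h=2$. The slopes lie in $[0,1]$ on $\M_2$.

On a suitable smooth alteration of a component of $\M_{11}$, the scheme $A^{\rm KS}$ is isogenous to a power of $E$. All special endomorphisms of a fibre extend, and they trivialize $\sL$. So the standard models of the $L_s\otimes\sE$ form an abelian structure on $\M_{11}$.

For $2\le h\le10$, let $Z$ be the normalization of a component of $\M_h$ which is not contained in $\M_{h+1}$. The preimage $D$ of $\M_{h+1}$ is proper by Claim 1. By $(*)$, it is the support of an ample divisor on $\overline Z$. So it is the preimage of a hyperplane under a finite surjection $\overline Z\to\PP^{20-h}$. Lemma 4 extends the structure from $D$ to $Z$. Since $\M_h\setminus\M_{h+1}$ is smooth, these extensions define an abelian structure on $\M_h$.

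The resulting structure on $\M_2$ has three further properties. Each says that a certain morphism is algebraic, and each is clear at supersingular points. Each therefore follows from Claim 2 and Lemma 1, applied to the variety indicated.
\begin{itemize}
\item The action of $Q$ is algebraic. Use the components of $\M_2$.
\item For $x\in L_s$, the map $x\otimes1:\sE\to\sL_s\otimes\sE$ is algebraic. After scaling $x$, use a component through $(s,x)$ of the scheme of special endomorphisms over $\M_2$. It has dimension at least $17$.
\item The classes descend to $\M'$. Use the components of $\M_2\times_{\M'}\M_2$.
\end{itemize}

By the second property and the polarization, the model at $s$ is the product of the standard model of $L_s\otimes\sE$ and a model of $L_s^\perp\otimes\sE$. For a period point $s$ of $K$, we define $\mathbf A(K)$ to be the second factor.

By the third property, it does not depend on the lift from $\M'$ to $\M$. It does not depend on the orientation either. Indeed, the isometry $-1$ of the lattice reverses the orientation and is trivial on the discriminant group. So the two orientations give isomorphic period maps, whose identifications of cohomology differ by a sign. This holds over $\mathbb C$, and hence on the normal integral models.

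Finally, let $\K\to S$ be as in (b). After an alteration of $S$, the generic period point lifts to $\M$. By normality, the period maps of the local resolutions then lift too. They agree generically, so they glue to a morphism $S\to\M_2$ under which $\sL$ pulls back to $\sP(\K)$. This proves (b). $\blacksquare$

\noindent\textbf{Step 4. A complete threefold of narrow surfaces.}

Write $a_i=\sum_jv_{ij}^{2i}t^j$, and take the $v_{ij}$ as homogeneous coordinates on a projective space $\PP^r$. Twisting $y$ by $\OO(2)$ and $z$ by $\OO(m)$, we see that the $X_f$ are the fibres of a flat projective morphism $\X\to\PP^r$. Fix a relatively ample $\xi$.

All fibres have $h^1(\OO)=0$ and $h^2(\OO)=2$. The entries of the Hasse--Witt matrix, which describes Frobenius on $H^2(\OO)$, are the coefficients of $y^{p-1}t^{pi-j}$ in $f^{(p-1)/2}$, for $i,j\in\{1,2\}$. We consider three closed subsets of $\PP^r$:
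\begin{itemize}
\item $\B$, where $f$ is not admissible;
\item $\N$, where Frobenius is nilpotent on $H^2(\OO)$;
\item the linear subspace $\E$, where $f$ is even, that is, $f=\varphi(t^2,y)$.
\end{itemize}
On $\E$ the Hasse--Witt matrix is diagonal. Its entries $h_1,h_2$ are the coefficients of $(yt)^{p-1}$ and $(yt^2)^{p-1}$.

\textbf{Lemma 6} {\it The set $\B\cap\N\cap\E$ has codimension at least $7$ in $\E$.}

\textbf{Proof of Lemma 6:} We count in the affine space of even polynomials $f=\sum c_{ij}y^it^{2j}$. It has dimension $21$ for $m=3$ and $20$ for $m=5$. Since $p$ is odd, $f$ fails to be admissible exactly when it has a multiple factor, or when at some point it lies in $\m^4$ or in $(x_1,x_2^2)^3$ for some local coordinates $x_1,x_2$.

If $f$ has a multiple factor, then $f=g^2g'$ with $g,g'$ even and monic in $y$. These polynomials form a set of dimension $8$ for $m=3$ and $11$ for $m=5$. The codimension is at least $9$.

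Next suppose that there is a bad point with $t\ne0,\infty$, and use the coordinate $u=t^2$. For $m=5$, the $4$-jet of $\varphi$ at a given point is arbitrary, and both bad conditions have codimension $10$ on $4$-jets. Letting the point vary leaves codimension at least $8$. For $m=3$, the condition is that after a substitution $y\mapsto y+\alpha+\beta u$, each $a_i$ vanishes to order $2i$ at some $u_0$. This has codimension at least $12-3=9$.

The cases $t=0$ and $t=\infty$ are symmetric. In the first, translate $y$ so that the bad point is the origin. This uses one parameter and preserves $\N$. A nonzero cubic form which is a cube and is even in $t$ is a multiple of $y^3$. So one of the following holds:
$$c_{ij}=0\ \text{ for }\ i+2j<4,\qquad\text{or}\qquad c_{ij}=0\ \text{ for }\ i+j<3.$$
Each alternative imposes six conditions, and the first is possible only for $m=5$. In both, the index $(2,1)$ lies on the boundary line and $(2,2)$ lies beyond it. Hence $h_1$ involves only coefficients on the boundary line. It is monic of degree $\frac{p-1}2$ in $c_{21}$ and does not involve $c_{22}$. On the other hand, $h_2$ is monic of degree $\frac{p-1}2$ in $c_{22}$. So $h_1=h_2=0$ imposes two more conditions, and the codimension is at least $6+2-1=7$. $\blacksquare$

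\textbf{Lemma 7} {\it Let $\Pi\subset\PP^r$ be a linear subspace. The narrow locus is closed in $\Pi\setminus\B$ and is contained in $\N$. It has codimension at most $3$ at each of its points.}

\textbf{Proof of Lemma 7:} Over $\Pi\setminus\B$, the formal Brauer group is a smooth formal group of dimension two [AM77]. At a geometric point, its Cartier module is $M=H^2(X_f,W\OO)=H^2(Y_f,W\OO)$. The space $M[1/p]$ is the part of $H^2_{\cris}(Y_f)[1/p]$ of slopes $<1$ [Il79].

For any smooth formal group of dimension two, the slopes $\lambda$ of $M[1/p]$ satisfy $\sum(1-\lambda)\le2$, with equality exactly when the height is finite. So the only possible slopes below $\frac12$ are $0$ and $\frac13$. Slope $0$ occurs if and only if $F$ is not nilpotent on $M/VM$. When $F$ is nilpotent there, slope $\frac13$ occurs if and only if the height is $3$, that is, $\dim M/FM=1$. By $V$-adic completeness, this is equivalent to $\dim M/(FM+V^2M)=1$.

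Locally on the base, choose a $V$-basis and write the structure equations
$$Fe_i=\sum_{n\ge0}\sum_jV^n[c_{n,ij}]e_j,\qquad C_n=(c_{n,ij}).$$
There is no slope below $\frac12$ exactly when $F$ is nilpotent on $M/VM$ and $\dim M/(FM+V^2M)\ge2$. These conditions are closed, and they depend only on $C_0$ and $C_1$.

Let $R$ be the complete local ring of $\Pi$ at a narrow point. Consider the formal group over $R$ with structure matrices $C_0,C_1,1,0,0,\dots$. It has the same narrow locus. Its closed fibre has finite height, since $\dim M/FM\le4$ there. It therefore defines a $p$-divisible group over $R$. Let $\mathfrak C$ be the Dieudonn\'e crystal of the dual group. At every point of $\Spec R$, the slopes $<1$ of $\mathfrak C$ are those of the Cartier module.

Start with $Z_0=\Spec R$, and remove in turn the loci where $(2,0)$, $(1,0)$ and $(3,1)$ is a break point of $\mathfrak C$. This gives closed subsets $Z_0\supset Z_1\supset Z_2\supset Z_3$, all containing the closed point, and $Z_3$ is the narrow locus. Apply Theorem 2 to an irreducible component of $Z_{i-1}$ of largest dimension. It gives $\dim Z_i\ge\dim Z_{i-1}-1$. $\blacksquare$

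Let $s_0\in\PP^r$ represent the surface of Theorem 5. The case $s_0\in\E$ is settled at the start of Step 5, so assume $s_0\notin\E$. Then $\E$ is a hyperplane in the span $\E'$ of $\E$ and $s_0$. By Lemma 6, the projective set $\B\cap\N\cap\E'$ has codimension at least $7$ in $\E'$. It does not contain $s_0$. So there is a six-dimensional linear subspace $\Pi\subset\E'$ through $s_0$ which misses it.

By Lemma 7, the narrow locus of $\Pi$ is closed in the projective set $\Pi\cap\N$, and it has dimension at least $3$ at $s_0$. We conclude:

{\it There is an irreducible projective threefold $S_0\subset\Pi$ through $s_0$, all of whose points are admissible and narrow. The set $S_0\cap\E$ is a hyperplane section of $S_0$.}

\noindent\textbf{Step 5. The abelian scheme.}

Let $f=\varphi(t^2,y)$ be admissible. The quotients of $z^2=f$ by the involutions $(t,y,z)\mapsto(-t,y,\pm z)$ are
$$K_0:\ w^2=\varphi(u,y),\qquad K_1:\ w^2=u\,\varphi(u,y).$$
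Their roles are exchanged in the chart at $t=\infty$.

For $m=5$, complete them to double planes branched along the quintic $\varphi=0$ and a line. The one point of the plane outside the two charts is a smooth point of the branch curve. Elsewhere the singularities are tame quotients of rational singularities. They are rational hypersurface singularities, hence rational double points.

For $m=3$, write $\varphi=y^3+\sum b_i(u)y^{3-i}$ and take the Weierstrass models of height two with coefficients $b_i$ and $u^ib_i$. They are minimal, since a failure of minimality would pass to $f$.

In both cases we obtain families $\K_0,\K_1$ of K3 surfaces over $\E\setminus\B$. They have a quasi-polarization of degree two: the pullback of a line, or the zero section plus twice a fibre. We also write $K_i$ for the resolved fibres.

The product of the two involutions is $z\mapsto-z$. Its quotient is rational, so it acts by $-1$ on $\sT(Y_f)$. Hence pullback gives an isomorphism
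\begin{equation}\label{split}
\sT(K_0)\oplus\sT(K_1)\simeq\sT(Y_f)
\end{equation}
which multiplies the pairing by $2$. By Theorem 1, $\sT(Y_f)$ has no nonzero Tate class. This proves Theorem 5 for $s_0\in\E$. It also shows that $K_0$ and $K_1$ are non-ordinary when $Y_f$ is narrow.

Choose a finite cover of $S_0$ over which $\X$ is resolvable, and a smooth projective alteration $S'$ of that cover. Let $D'\subset S'$ be the reduced preimage of $\E$, and put $\sH=\sP(\X)\otimes\sE$. For $d\in D'$, the decompositions \eqref{dec} and \eqref{split} make
\begin{equation}\label{class}
\mathbf A(K_{0,d})\times\mathbf A(K_{1,d})\times(\text{standard model of }N_d\otimes\sE)
\end{equation}
a class of models of $\sH_d$.

\textbf{Claim 3:} {\it The classes \eqref{class} form an abelian structure on $D'$.}

\textbf{Proof of Claim 3:} For each component of $D'$, choose a smooth connected $T$ which is proper and surjective over it and has the following properties. The $\K_i$ are resolvable over $T$. Their abelian structures from Lemma 5 are induced by models $A_i$ over $T$. Finally, all divisor classes on the three geometric generic fibres are defined over the function field of $T$.

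These classes extend to line bundles on the local resolutions, which are regular. The primitive ones span constant summands of $\sP(\K_i)$ and $\sP(\X)$. Let $\sT_i$ and $\sT_\X$ be the orthogonal complements. By Lemma 1, the constant summands split off from $A_i$ up to isogeny. What remains is a model $A'_i$ of $\sT_i\otimes\sE$.

The quotient maps are finite \'etale on the smooth loci of the affine charts where $t\neq0$. So Lemma 3 gives a morphism $\sT_0\oplus\sT_1\to\sT_\X$. By the argument for \eqref{split}, applied at the geometric generic point, it is an isomorphism which doubles the pairing. The product of $A'_0\times A'_1$ with the standard model of the constant summand is therefore a model of $\sH$ over $T$.

By Lemma 3, at each point this isomorphism respects rational divisor classes and equals \eqref{split} on the transcendental parts. So the model induces the classes \eqref{class}. $\blacksquare$

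A finite linear projection $S_0\to\PP^3$ exhibits $D'$ as the preimage of a hyperplane. We apply Lemma 4 and replace $S'$ by a further smooth projective alteration. The result is:

{\it There is a model $A$ of $\sP(\X)\otimes\sE$ over $S'$ which induces the classes \eqref{class} on $D'$.}

The action of $Q$ is algebraic at the points of $D'$, so it is algebraic on $A$ by Lemma 1.

\noindent\textbf{Step 6. Moving a Tate class to the divisor.}

Let $S'\to S\to S_0$ be the Stein factorization. The family $\X$ is resolvable over the threefold $S$. Choose $s\in S$ above $s_0$ and a resolution $\Y$ near $s$. Put $Y=Y_s$, and let $\sP(Y)$ be its primitive cohomology.

The fibre of $S'$ over $s$ is connected, and $\sH$ is constant on it. By Lemma 1, the $A_{s'}$ with $s'$ in this fibre are equivalent models of $\sP(Y)\otimes\sE$. Hence the $\Q$-space
$$\Lambda=\{c:\one\to\sP(Y)\ \mid\ c\otimes1:\sE\to\sH^1(A_{s'})\text{ is algebraic}\}$$
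does not depend on $s'$.

In each realization, $Q$ spans the full matrix algebra of $\sE$. So the maps $\sE\to\sP(Y)\otimes\sE$ which commute with $Q$ are exactly those of the form $c\otimes1$. Thus $\Lambda$ is the space of $Q$-equivariant elements of $\Hom(A_{s'},E)\otimes\Q$. By Theorem 0, $\Lambda\otimes\Q_\ell$ is the space of primitive Tate classes of $Y$. It remains to show that $c_\ell$ is a rational divisor class for every $c\in\Lambda$.

\textbf{Claim 4:} {\it There is a nonconstant arc $\Spec k[[\tau]]\to S$ centred at $s$ along which $c_p$ extends to a horizontal Frobenius invariant section.}

\textbf{Proof of Claim 4:} By [Il79, II.5], a multiple of $c_p$ comes from a class $\gamma$ in the flat cohomology group $H^2(Y,\Z_p(1))$. Let $R=\widehat\OO_{S,s}$. Let $\Phi$ be the formal Brauer group of $\Y$ over $R$, which is smooth of dimension two.

Let $R'$ be an Artinian local $R$-algebra with residue field $k$ and maximal ideal $\m'$. The sheaf $1+\m'\OO_{\Y_{R'}}$ is killed by a power of $p$. Its $H^1$ vanishes, and its $H^2$ is $\Phi(\m')$. The cohomology of $\Z_p(1)$ is the derived $p$-completion of that of $\mathbb G_m[-1]$. So we have a functorial exact sequence
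$$0\to H^2(\Y_{R'},\Z_p(1))\to H^2(Y,\Z_p(1))\to\Phi(\m').$$
The images of $\gamma$ define a point of $\Phi(\m_R)$, which is given by two elements of $\m_R$. Since $\dim R=3$, there is a nonconstant local homomorphism $R\to k[[\tau]]$ which kills both. Then $\gamma$ lifts compatibly to all the thickenings $Y_n=\Y\otimes k[\tau]/(\tau^n)$.

Let $P$ be the perfect complex which computes the crystalline cohomology of this family over $W[[\tau]]$, with Frobenius lift $\phi(\tau)=\tau^p$. By base change, the crystalline Chern classes of the lifts are compatible elements of $H^2(P\otimes^{L}W[\tau]/(\tau^n))$. Their limit is an element $\tilde c\in H^2(P)$ with $F\tilde c=p\tilde c$.

We have $p\nabla\tilde c=(F\otimes d\phi)(\nabla\tilde c)$. After inverting $p$, this makes $\nabla\tilde c$ divisible by every power of $\tau$, so $\nabla\tilde c=0$. The section $\tilde c$ is primitive, since it is primitive at $\tau=0$. $\blacksquare$

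After a finite extension of $k[[\tau]]$, the arc lifts to $S'$. Let $s'$ be its centre. After scaling $c$, the map $c\otimes1$ comes from a homomorphism $\theta:A_{s'}\to E$. By Claim 4 and a further scaling, $\theta[p^\infty]$ extends along the arc. By the Serre--Tate theorem, so does $\theta$.

Let $Z$ be an irreducible component of $\underline{\Hom}(A,E)$ which contains this arc. It is finite over $S'$. Its image in $S_0$ is closed and has positive dimension, so it meets the hyperplane section $S_0\cap\E$. Choose a smooth connected curve $\Gamma\to Z$ whose image contains $(s',\theta)$ and a point above some $d\in D'$.

The universal homomorphism over $\Gamma$ commutes with $Q$, since it does so at one point. Therefore $c$ extends to a morphism $\one\to\sP(\X_\Gamma)$, and $c\otimes1$ is algebraic at every point of $\Gamma$.

At $d$ the model is \eqref{class}. The $\mathbf A(K_{i,d})$ have no nonzero homomorphism to $E$, because the $\sT(K_{i,d})$ have no nonzero Tate class. Hence $c_d\otimes1$ is an algebraic map to the standard factor. It lies in $N_d\otimes Q$ and commutes with $Q$, so $c_d\in N_d$. In other words, a multiple of $c_d$ is the class of one line bundle on $Y_d$, in all realizations at once.

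Its crystalline class extends horizontally along $\Gamma$. By Theorem 3, a power of the line bundle extends over the complete local ring of $\Gamma$ at this point. So $c_\ell$ is a rational divisor class on the geometric generic fibre over $\Gamma$. By specialization, it is a rational divisor class on $Y$. This completes the proof of Theorem 5. $\blacksquare$

\noindent First application of Theorem 5:

Let $J$ be an elliptic curve over $\F_q(t)$ of height three, that is, with minimal discriminant of degree $36$. Write $L(J,s)=\prod_i(1-\alpha_iq^{-s})$.

\textbf{Corollary 1} {\it Assume that $q$ is odd and that every $\alpha_i/\sqrt q$ is an algebraic integer. Then
$$\mathrm{rank}\,J(\F_q(t))=\mathrm{ord}_{s=1}L(J,s).$$
Moreover, the Tate--Shafarevich group of $J$ is finite, and the Birch and Swinnerton-Dyer formula for the leading coefficient holds.}

\textbf{Proof of Corollary 1:} A minimal Weierstrass equation of $J$ gives an admissible $f$ with $(m,e)=(3,6)$. The eigenvalues of Frobenius on $H^2(Y_f,\Q_\ell)$ are the $\alpha_i$, together with numbers $q\zeta$ for roots of unity $\zeta$. So $Y_f$ is narrow, and it satisfies the Tate conjecture by Theorem 5. The Tate conjecture for an elliptic surface implies all three assertions for its generic fibre, cf.\ [Ta66b], [Mi75], [KT03]. $\blacksquare$

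\noindent Second application of Theorem 5:

\textbf{Corollary 2} {\it Let $f$ be admissible and defined over $\F_q$, of either type, and suppose that $Y_f$ is narrow. Then the Brauer group of $Y_f$ over $\F_q$ is finite, and the Artin--Tate formula holds.}

\textbf{Proof of Corollary 2:} By [Mi75], both assertions follow from the Tate conjecture for the surface. $\blacksquare$

The last statement shows how many surfaces are covered.

\textbf{Proposition 1} {\it For every odd $p$ and for both types, the narrow locus in $\PP^r\setminus\B$ is nonempty, and all its components have codimension at most $3$. It contains surfaces which are not supersingular.}

\textbf{Proof of Proposition 1:} The bound is Lemma 7. The set $\N\cap\E$ is cut out in $\E$ by $h_1=h_2=0$. It is nonempty of codimension at most $2$, so by Lemma 6 none of its components lies in $\B$. At its admissible points, \eqref{split} shows that neither K3 surface has slope $0$. Both are then narrow, and so is $Y_f$.

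These even polynomials form a set of dimension at least $19$ for $m=3$ and $18$ for $m=5$. The quasi-polarized surface $K_0$ determines its Weierstrass model, or its branch sextic. Up to finitely many choices, it therefore determines $\varphi$ modulo a group of coordinate changes of dimension $7$, respectively $6$. So $K_0$ varies in a family of dimension at least $12$. The supersingular locus has dimension $9$. $\blacksquare$

Remark: The proof does not reach the surfaces with a slope $0$ or $\frac13$, and these include the general member of each family. For them the slopes of $H^2$ are spread over an interval of length greater than one, so no twist is the $H^1$ of an abelian variety. The equality $p_g=2$ enters through the dimension count. Lemma 6 provides six parameters, purity uses three, and the Tate class uses two, which leaves the curve $\Gamma$.

\newpage
\noindent\textbf{\Large References}

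\noindent[AM77] Michael Artin and Barry Mazur: {\it Formal groups arising from algebraic varieties}, Ann. Sci. \'Ecole Norm. Sup. 10 (1977).

\noindent[Ar74] Michael Artin: {\it Algebraic construction of Brieskorn's resolutions}, J. Algebra 29 (1974).

\noindent[ASD73] Michael Artin and Peter Swinnerton-Dyer: {\it The Shafarevich--Tate conjecture for pencils of elliptic curves on K3 surfaces}, Invent. Math. 20 (1973).

\noindent[BS17] Bhargav Bhatt and Peter Scholze: {\it Projectivity of the Witt vector affine Grassmannian}, Invent. Math. 209 (2017).

\noindent[Ch13] Fran\c cois Charles: {\it The Tate conjecture for K3 surfaces over finite fields}, Invent. Math. 194 (2013).

\noindent[De72] Pierre Deligne: {\it La conjecture de Weil pour les surfaces K3}, Invent. Math. 15 (1972).

\noindent[De73] Pierre Deligne: {\it Th\'eor\`eme d'int\'egralit\'e}, appendix to Expos\'e XXI of SGA 7 II, Lecture Notes in Math. 340, Springer, 1973.

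\noindent[GY25] Haoyang Guo and Ziquan Yang: {\it The Tate conjecture for surfaces of geometric genus one -- embracing singularities}, arXiv:2501.18541.

\noindent[HM68] Heisuke Hironaka and Hideyuki Matsumura: {\it Formal functions and formal embeddings}, J. Math. Soc. Japan 20 (1968).

\noindent[HYZ22] Paul Hamacher, Ziquan Yang and Xiaolei Zhao: {\it On the Tate conjecture for divisors on varieties with $h^{2,0}=1$ in positive characteristics}, arXiv:2207.11904.

\noindent[IIK21] Kazuhiro Ito, Tetsushi Ito and Teruhisa Koshikawa: {\it CM liftings of K3 surfaces over finite fields and their applications to the Tate conjecture}, Forum Math. Sigma 9 (2021).

\noindent[Il79] Luc Illusie: {\it Complexe de de Rham--Witt et cohomologie cristalline}, Ann. Sci. \'Ecole Norm. Sup. 12 (1979).

\noindent[Jo95] Aise Johan de Jong: {\it Crystalline Dieudonn\'e module theory via formal and rigid geometry}, Publ. Math. IH\'ES 82 (1995).

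\noindent[Jo96] Aise Johan de Jong: {\it Smoothness, semi-stability and alterations}, Publ. Math. IH\'ES 83 (1996).

\noindent[Jo98] Aise Johan de Jong: {\it Homomorphisms of Barsotti--Tate groups and crystals in positive characteristic}, Invent. Math. 134 (1998).

\noindent[JO00] Aise Johan de Jong and Frans Oort: {\it Purity of the stratification by Newton polygons}, J. Amer. Math. Soc. 13 (2000).

\noindent[Ke22] Kiran Kedlaya: {\it Notes on isocrystals}, J. Number Theory 237 (2022).

\noindent[Ki17] Mark Kisin: {\it Mod $p$ points on Shimura varieties of abelian type}, J. Amer. Math. Soc. 30 (2017).

\noindent[KP21] Raju Krishnamoorthy and Ambrus P\'al: {\it Rank 2 local systems and abelian varieties}, Selecta Math. 27 (2021).

\noindent[KT03] Kazuya Kato and Fabien Trihan: {\it On the conjectures of Birch and Swinnerton-Dyer in characteristic $p>0$}, Invent. Math. 153 (2003).

\noindent[Li14] Jinghao Li: {\it Purity results on $F$-crystals}, arXiv preprint, 2014.

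\noindent[LP17] Christopher Lazda and Ambrus P\'al: {\it Cycle classes in overconvergent rigid cohomology and a semistable Lefschetz $(1,1)$ theorem}, arXiv:1701.05017.

\noindent[Ma14] Davesh Maulik: {\it Supersingular K3 surfaces for large primes}, Duke Math. J. 163 (2014).

\noindent[Mi75] James Milne: {\it On a conjecture of Artin and Tate}, Ann. of Math. 102 (1975).

\noindent[Mo19] Matthew Morrow: {\it A variational Tate conjecture in crystalline cohomology}, J. Eur. Math. Soc. 21 (2019).

\noindent[MP15] Keerthi Madapusi Pera: {\it The Tate conjecture for K3 surfaces in odd characteristic}, Invent. Math. 201 (2015).

\noindent[MP16] Keerthi Madapusi Pera: {\it Integral canonical models for Spin Shimura varieties}, Compos. Math. 152 (2016).

\noindent[MP19] Keerthi Madapusi Pera: {\it Toroidal compactifications of integral models of Shimura varieties of Hodge type}, Ann. Sci. \'Ecole Norm. Sup. 52 (2019).

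\noindent[NO85] Niels Nygaard and Arthur Ogus: {\it Tate's conjecture for K3 surfaces of finite height}, Ann. of Math. 122 (1985).

\noindent[Og01] Arthur Ogus: {\it Singularities of the height strata in the moduli of K3 surfaces}, in Moduli of abelian varieties, Progr. Math. 195, Birkh\"auser, 2001.

\noindent[PZ19] Gregory Pearlstein and Zheng Zhang: {\it A generic global Torelli theorem for certain Horikawa surfaces}, Algebr. Geom. 6 (2019).

\noindent[Ta66a] John Tate: {\it Endomorphisms of abelian varieties over finite fields}, Invent. Math. 2 (1966).

\noindent[Ta66b] John Tate: {\it On the conjectures of Birch and Swinnerton-Dyer and a geometric analog}, S\'eminaire Bourbaki, Expos\'e 306, 1966.

\noindent[Va06] Adrian Vasiu: {\it Crystalline boundedness principle}, Ann. Sci. \'Ecole Norm. Sup. 39 (2006).

\noindent[Ya10] Yanhong Yang: {\it An improvement of de Jong--Oort's purity theorem}, arXiv:1004.3090.

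\end{document}
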